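# Sharper Space Bounds for Hypergraph Cut Sparsification in Insertion-only and Bounded-deletion Streams

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the memory needed to compute, in one pass, a $(1\pm\epsilon)$ cut-sparsifier of a hypergraph with $n$ vertices, at most $m$ hyperedges, and arity at most $r$. Let $\ell=r\log(2n/r)$, so that naming a hyperedge takes $\Theta(\ell)$ bits. Khanna, Putterman, and Sudan gave algorithms using $\tilde O(nr/\epsilon^2)$ bits without deletions and $\tilde O(nr\log k/\epsilon^2)$ bits with $k$ deletions. The best insertion-only bound to date is $\epsilon^{-2}nr\log^2 n\cdot\mathrm{poly}(\log\log m)$.

We show that $O(\epsilon^{-2}n\ell\cdot\min\{\log n,(\log\log m)^3\})$ bits suffice for insertion-only streams, and that $\Omega(\epsilon^{-2}n\ell)$ bits are necessary. The upper bound rests on a static result: every hypergraph has a cut-sparsifier with $O(n/\epsilon^2)$ hyperedges. This is optimal and improves the earlier bound of $O(n\log n/\epsilon^2)$.

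With $k$ deletions we use $O(\epsilon^{-2}n\ell\log n\cdot\log(2+\epsilon^2k/\log n))$ bits. For constant $\epsilon$ and $k\ge\log n$, we prove that this is optimal up to a constant factor among algorithms that succeed with high probability.

## 1 Introduction

This paper concerns the space complexity of hypergraph cut sparsification in the streaming model.

A hyperedge is *cut* by a vertex set $S$ if it meets both $S$ and its complement. We write $\mathrm{cut}_H(S)$ for the total weight of such hyperedges in $H=(V,E)$. A $(1\pm\epsilon)$ *cut-sparsifier* of $H$ is a reweighted sub-hypergraph $\tilde H$ with
$$\mathrm{cut}_{\tilde H}(S)\in(1\pm\epsilon)\,\mathrm{cut}_H(S)\qquad\text{for all }S\subseteq V.$$
Chen, Khanna, and Nagda [CKN20] proved that $O(n\log n/\epsilon^2)$ hyperedges suffice. The lower bound, inherited from graphs, is $\Omega(n/\epsilon^2)$ [ACK+16].

Building on their linear sketch [KPS24], Khanna, Putterman, and Sudan [KPS25] computed sparsifiers in $\tilde O(nr/\epsilon^2)$ bits for insertion-only streams, and in $\tilde O(nr\log k/\epsilon^2)$ bits for streams with $k$ deletions. Here $\tilde O$ hides an unspecified power of $\log n$. They also gave a lower bound of $\Omega(nr\log(k/n))$.

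For insertion-only streams, Cohen-Addad, Woodruff, Xie, and Zhou [CWXZ25] obtained explicit logarithmic factors, even for spectral sparsifiers. After an improvement by Liu and Zhang [LZ26], their bound is
$$\epsilon^{-2}nr\log^2n\cdot\mathrm{poly}(\log\log m)\ \text{ bits}.\tag{1}$$
Two questions remain.

1. The bound (1) pays for more than $n\log n/\epsilon^2$ hyperedges. Can an insertion-only algorithm store fewer?
2. When deletions are allowed, which of the hidden logarithms are necessary, and does $\epsilon^{-2}$ really multiply $\log k$?

### 1.1 Our Contributions

Let $N$ be the number of possible hyperedges, and let $\ell=r\log(2n/r)=\Theta(\log N)$. Let $m\le N$ bound the number of hyperedges present at any time. Our algorithms succeed with probability $1-n^{-c}$ for any fixed $c$.

**Theorem 1.1.** *A $(1\pm\epsilon)$ cut-sparsifier can be computed from an insertion-only stream in*
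$$O\Big(\frac{n\ell}{\epsilon^2}\cdot\min\{\log n,\ (\log\log m)^3\}\Big)\ \text{ bits.}$$

Since $\ell\le r\log n$, the first term of the minimum removes the $\mathrm{poly}(\log\log m)$ factor from (1). The second removes a factor of $\log n$ instead. For $m\le 2^{\mathrm{polylog}(n)}$, the algorithm holds fewer hyperedges than the earlier *static* bound allows, so that bound has to be improved first.

**Theorem 1.2.** *Every weighted hypergraph on $n$ vertices has a $(1\pm\epsilon)$ cut-sparsifier with $O(n/\epsilon^2)$ hyperedges.*

The next two theorems address the second question.

**Theorem 1.3.** *For every $k\ge0$, a $(1\pm\epsilon)$ cut-sparsifier can be computed from a stream with at most $k$ deletions in*
$$O\Big(\frac{n\ell\log n}{\epsilon^2}\cdot\log\Big(2+\frac{\epsilon^2\min\{k,m\}}{\log n}\Big)\Big)\ \text{ bits.}$$

**Theorem 1.4.** *Let $3\le r\le n$, $n^{-1/2}\le\epsilon<1$, and $0\le k\le N$. An algorithm that outputs a $(1\pm\epsilon)$ cut-sparsifier with probability $1-1/n$ on every stream with at most $k$ deletions needs*
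$$\Omega\Big(\frac{n\ell}{\epsilon^2}\log(2+\epsilon^4k)\;+\;n\ell\log n\cdot\log\Big(1+\frac k{\log n}\Big)\Big)\ \text{ bits.}$$
*The first term is needed even for success probability $2/3$.*

Thus for constant $\epsilon$ and $\log n\le k\le N$, the space complexity is
$$\Theta\big(nr\log(2n/r)\cdot\log n\cdot\log(2+k/\log n)\big).$$

Some gaps remain. Theorem 1.1 exceeds the lower bound by the factor $\min\{\log n,(\log\log m)^3\}$. For $k\ge\epsilon^{-5}+\log n$, Theorem 1.3 exceeds it by $O(\min\{\epsilon^{-2},\log n\})$. Our results concern cuts only, not spectral sparsifiers. They also concern space only: both algorithms use exhaustive search and take exponential time.

**Related Work.** For ordinary graphs, the $\mathrm{poly}(\log\log n)$ overhead in Theorem 1.1 was already achieved in [CWXZ25], and [CKST19] proves an $\Omega(n\log n/\epsilon^2)$-bit lower bound. Cheung et al. [CHH+26] and Chao et al. [CCMW26], extending [NY19], showed that finding a spanning forest of a graph under $k$ deletions with high probability takes $\Theta(n\log^2n\log(1+k/\log n))$ bits. The second term of Theorem 1.4 is the hypergraph analogue of their lower bound. By Theorem 1.3, for $k\ge\log n$ a constant-accuracy graph sparsifier costs asymptotically no more than a spanning forest.

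### 1.2 Technical Overview

#### 1.2.1 Sparsifiers of Linear Size

We follow the plan that Reis and Rothvoss [RR26] introduced for $\ell_1$ sparsifiers. One shows that a random perturbation of the weights decreases no cut with probability $2^{-O(n)}$, makes this two-sided, and applies partial coloring. Basu, Kothari, Meka, and Tudose [BKMT26] carried out the first step for abelian Cayley graphs, using the fact that a translation-invariant process is equally likely to be minimized anywhere.

Perturbed hypergraph cuts have no such invariance. We build a different Gaussian process that does, and compare the two by Slepian's inequality. Since the resulting bound is Gaussian, we also give a Gaussian symmetrization step. It combines a fixed-point rescaling with the entropy argument of Milman and Pajor [MP00].

#### 1.2.2 Sampling with Rates Read from the Summary

As in [CWXZ25], we shorten the stream by importance sampling, run merge-and-reduce on the sample, and take the sampling rates from the current summary. Our rates come from Quanrud's notion of strength [Qua24].

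A sparsifier need not preserve strengths, so these rates may be much lower than the true strengths would justify. They also depend on earlier coin flips. We handle both issues with one potential function, a sum over all cuts, which barely grows when a strong component is contracted.

#### 1.2.3 Handling Deletions

As in [KPS24], we process the sampling rates from smallest to largest and contract strong components along the way. At large rates we use vertex sketches that cancel inside contracted sets, in the style of [AGM12, GMT15]. At small rates we contract irrevocably during the stream, as in [KPS25]. A similar division appears in [CHH+26].

A random linear code gives a sketch with no logarithmic loss, provided that *every* sub-family of the contracted vertices spans few hyperedges. This is delicate because the contraction is chosen from a sample. We therefore choose it with the exponential mechanism [MT07]. As in adaptive data analysis [DFH+15], the sample then stays nearly fresh even after we condition on the choice.

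#### 1.2.4 Lower Bounds

We hide symbols in geometrically growing numbers of hyperedges, as Jowhari, Sağlam, and Tardos [JST11] did for samplers. Complete bipartite gadgets give the factor $\epsilon^{-2}$. Repeated adaptive queries to one memory state, an idea from [KNP+17], give the factor $\log n$.

### 1.3 Organization

Section 2 collects definitions and tools. Sections 3, 4, 5, and 6 prove Theorems 1.2, 1.1, 1.3, and 1.4, respectively.

## 2 Preliminaries

### 2.1 Definitions

Logarithms are to base 2, and $n$ is larger than a suitable constant. Hyperedges have between $2$ and $r$ vertices, so $\ell\ge\log n$ and $m\le N\le2^n$. We write $c_e(S)\in\{0,1\}$ for the indicator that $S$ cuts $e$.

A stream is fixed in advance. Each update inserts an absent hyperedge or deletes a present one. The algorithm knows $n,r,m,k,\epsilon$ and may flip fresh coins. Its space includes stored seeds and all working memory, and it aborts rather than exceed its bound.

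An event holds *with high probability* (whp) if it fails with probability at most $n^{-c'}$, where $c'$ can be made as large as desired by increasing the constant $C$ in our parameters.

A *family* is a collection of disjoint nonempty vertex sets. A *coarsening* of a family is obtained by merging groups of its members. We write $Q|_W$ for the members of $Q$ contained in $W$.

For a weighted hypergraph $G$, possibly with parallel hyperedges, let $G[Q]$ consist of the hyperedges that lie inside $\bigcup Q$ but inside no single member of $Q$. Let $G(Q)$ be their total weight. If $P$ is a partition of $V$, the hyperedges of $G[P]$ are said to *cross* $P$.

**Definition 2.1.** A family $Q$ is *$\lambda$-strong* in $G$ if $G(R)\ge\lambda(|R|-1)$ for every coarsening $R$ of $Q$. A vertex set is $\lambda$-strong if its family of singletons is. The hypergraph $G$ is *$\lambda$-sparse over* a partition $P$ if $G(Q)<\lambda(|Q|-1)$ for every $Q\subseteq P$ with $|Q|\ge2$.

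### 2.2 Tools from Prior Work

The following properties of strength are essentially in [Qua24, KPS24], and (e) uses Karger's contraction argument [Kar93]. We prove them in the form we need.

**Claim 2.2.**

- **(a)** An inclusion-minimal $Q\subseteq P$ violating $\lambda$-sparsity is $\lambda$-strong.
- **(b)** Let $G$ be $\lambda$-sparse over $P$. If $Q$ is $\lambda$-strong and each member of $Q$ lies in a part of $P$, then $\bigcup Q$ lies in one part of $P$.
- **(c)** Let $Q$ be a coarsening of $Q_0$. If $Q$ and all the families $Q_0|_W$, $W\in Q$, are $\lambda$-strong, then so is $Q_0$.
- **(d)** If $G$ is $\lambda$-sparse over $P$ and $P'$ coarsens $P$, then $G(P)-G(P')\le\lambda(|P|-|P'|)$.
- **(e)** If $Q$ is $\lambda$-strong and $a\ge1$ is an integer, at most $n^{2a}$ coarsenings $R$ of $Q$ have $G(R)\le a\lambda$.

*Proof.* (a) Let $R$ merge the groups $Q_1,\dots,Q_t$ of $Q$, where $t\ge2$. Minimality gives $G(Q_i)\le\lambda(|Q_i|-1)$. Hence $G(R)=G(Q)-\sum_iG(Q_i)\ge\lambda(t-1)$.

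(b) If $\bigcup Q$ meets $t$ parts of $P$, those parts form a family $Q'$ with $G(Q')\ge\lambda(t-1)$. Sparsity forces $t=1$.

(c) Let $R$ coarsen $Q_0$, and let $R^*$ be the finest common coarsening of $R$ and $Q$. Let $t_W$ count the members of $R$ meeting $W$. Counting separately the hyperedges of $G[R^*]$ and those inside each $W\in Q$ gives
$$G(R)\ge\lambda(|R^*|-1)+\lambda\sum_W(t_W-1)\ge\lambda(|R|-1).$$

(d) Sum the sparsity bound over the families $P|_W$ with $W\in P'$.

(e) Start from $Q$. While the current family has $s\ge a+2$ members, pick one of its hyperedges with probability proportional to weight and merge the members it meets. Then output a uniformly random coarsening of what remains. There are at most $s!\le n^a$ choices in this last step.

Fix $R$ with $G(R)\le a\lambda$. Each merging step avoids $G[R]$ with probability at least $1-a/(s-1)$. So $R$ is output with probability at least $n^{-a}\prod_{s=a+2}^n(1-\frac a{s-1})\ge n^{-2a}$. ∎

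To *close $P$ under $(G,\lambda)$* means to merge minimal violating families, one at a time, until $G$ is $\lambda$-sparse over $P$. This reads only $G[P]$.

Let $\Pi_\lambda(G)$ be the closure of the partition into singletons. By (a)–(c), its parts are the maximal $\lambda$-strong sets. In particular it coarsens when $G$ grows or $\lambda$ decreases.

**Claim 2.3.** Let $G$ have weights $p_e\le1$, and let the unweighted hypergraph $X$ contain each $e$ independently with probability $p_e$. Let $0<\eta\le1$ and $\lambda=\Omega(C\eta^{-2}\log n)$. For a fixed set $W$ and a fixed partition $P$, the following hold whp.

- **(i)** If $W$ is $\lambda$-strong in $G$, then $X(R)\in(1\pm\eta)G(R)$ for all partitions $R$ of $W$.
- **(ii)** If $G$ is $\lambda$-sparse over $P$, then $X$ is $2\lambda$-sparse over $P$.
- **(iii)** Every $Q\subseteq P$ with $G(Q)\ge\lambda(|Q|-1)$ has $X(Q)\ge\frac\lambda2(|Q|-1)$.

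*Proof.* Use Chernoff and union bounds. In (i), at most $n^{2a}$ nontrivial partitions have $\lceil G(R)/\lambda\rceil=a$. Each has $G(R)\ge a\lambda/2$, and so fails with probability at most $2\exp(-\eta^2a\lambda/6)$. In (ii) and (iii), at most $n^t$ families have size $t\ge2$, and each fails with probability at most $\exp(-\lambda(t-1)/8)$. ∎

We use three results without proof. Let $\gamma$ denote standard Gaussian measure.

**Theorem 2.4 ([Sle62]).** Let $X,Y$ be centered Gaussian vectors with $\mathbb EX_i^2=\mathbb EY_i^2$ and $\mathbb EX_iX_j\ge\mathbb EY_iY_j$ for all $i,j$. Then $\Pr[\forall i:X_i\ge0]\ge\Pr[\forall i:Y_i\ge0]$.

**Theorem 2.5 ([RR23], a case of Theorem 6 in the arXiv version).** There is a constant $C_0$ such that for every symmetric convex $D\subseteq\mathbb R^M$ with $\gamma(D)\ge\exp(-2M)$, some $x\in C_0D\cap[-1,1]^M$ has at least $M/2$ coordinates equal to $\pm1$.

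**Theorem 2.6 ([AGHP92]).** There is a distribution on $\mathbb F_2^u$, generated from $O(\log(u/\xi))$ random bits, under which every nontrivial character has expectation at most $\xi$ in absolute value. Each coordinate is computable in space linear in the seed length.

The indicator of a linear subspace is an average of characters. So under this distribution, every subspace has probability within $\xi$ of its uniform probability.

## 3 Building Sparsifiers of Linear Size

This section proves Theorem 1.2. Fix a hypergraph $H$ with $M$ hyperedges. For positive weights $w$, define the convex cone
$$K_w=\Big\{g\in\mathbb R^M:\ \sum_eg_ew_ec_e(S)\ge0\text{ for all }S\subseteq V\Big\}.$$

**Claim 3.1.** For all positive weights $w$, we have $\gamma(K_w)\ge2^{-n}$.

*Proof.* For each hyperedge $e$ and each unordered split $\{A,e\setminus A\}$, including the trivial split, take an independent standard Gaussian. Let $\xi_e(S)$ be the Gaussian attached to $\{e\cap S,e\setminus S\}$, and put $F(S)=\sum_ew_e\xi_e(S)/\sqrt2$.

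For fixed $T$, the map $S\mapsto S\triangle T$ permutes the splits of each hyperedge. Hence the process $F(\cdot\,\triangle T)$ has the same law as $F$. All $2^n$ sets are therefore equally likely to minimize $F$. So $Y_S=F(S)-F(\emptyset)$ is nonnegative for all $S$ with probability at least $2^{-n}$.

Now let $X_S=\sum_eg_ew_ec_e(S)$ for a standard Gaussian vector $g$. A hyperedge $e$ contributes to $\mathbb EX_SX_T$ or $\mathbb EY_SY_T$ only if both $S$ and $T$ cut it. In that case it contributes $w_e^2$ to the first. To the second it contributes $w_e^2$ if the two splits agree, and $w_e^2/2$ otherwise. Theorem 2.4 applies and gives the claim. ∎

**Claim 3.2.** Let $K\subseteq\mathbb R^M$ be a convex cone with $\gamma(K)\ge2^{-n}$. Put $b=\mathbb E[g\mid g\in K]$ and $D=\{u:b+u\in K,\ b-u\in K\}$. Then $\|b\|^2\le2n$ and $\gamma(\sqrt2D)\ge4^{-n}\exp(-M/2)$.

*Proof.* By Jensen's inequality,
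$$\exp(\|b\|^2)\le\mathbb E[\exp\langle b,g\rangle\mid g\in K]\le2^n\exp(\|b\|^2/2).$$
This gives the first bound.

Let $f$ be the Gaussian density conditioned on $K$, and let $z$ be the average of two independent draws from $f$. Its density $\rho(z)=2^M\int f(z+u)f(z-u)\,du$ is log-concave, because convolution preserves log-concavity. Substituting $f$ gives
$$\rho(b)=\gamma(K)^{-2}\,\pi^{-M/2}\exp(-\|b\|^2)\,\gamma(\sqrt2D).$$

Conditioning on a cone does not change the law of $\|g\|$, so $\mathbb E\|z\|^2=(M+\|b\|^2)/2$. We apply Jensen's inequality, and then nonnegativity of relative entropy with respect to the density $\pi^{-M/2}\exp(-\|z\|^2)$:
$$\ln\rho(b)\ge\mathbb E\ln\rho(z)\ge-\tfrac M2\ln\pi-\tfrac12(M+\|b\|^2).$$
Comparing the last two displays gives $\gamma(\sqrt2D)\ge\gamma(K)^2\exp(-M/2)$. ∎

**Claim 3.3.** If $H$ has weights $w$ and $M\ge n$, then it has a $(1\pm O(\sqrt{n/M}))$ cut-sparsifier with at most $7M/8$ hyperedges, in which no weight more than doubles.

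*Proof.* Let $\theta=4\sqrt{n/M}$. For $d\in(0,1]^M$, let $b(d)$ be the vector of Claim 3.2 for the cone with weights $(d_ew_e)_e$. It is continuous in $d$ by dominated convergence.

Since $\|b(d)\|^2\le2n$, the map
$$d\mapsto\big(\theta/\max\{\theta,|b_e(d)|\}\big)_e$$
sends the cube $[\min\{1,\theta/\sqrt{2n}\},1]^M$ to itself. By Brouwer's theorem it has a fixed point $d$. Write $b=b(d)$. Then $d_e|b_e|\le\theta$ for all $e$. Moreover, $d_e<1$ only when $|b_e|>\theta$, which happens for at most $2n/\theta^2=M/8$ hyperedges.

Let $D$ be the set of Claim 3.2 for this cone. Every $u\in D$ and every $S$ satisfy
$$\Big|\sum_eu_ed_ew_ec_e(S)\Big|\le\sum_eb_ed_ew_ec_e(S)\le\theta\,\mathrm{cut}_H(S).$$

As $M\ge n$, we have $\gamma(\sqrt2D)\ge\exp(-2M)$. Theorem 2.5 gives $x\in\sqrt2C_0D\cap[-1,1]^M$ which, after negation if necessary, has at least $M/4$ coordinates equal to $-1$. Take the new weights $w_e(1+d_ex_e)\in[0,2w_e]$. At least $M/4-M/8$ of them vanish, and each cut has relative error at most $\sqrt2C_0\theta$. ∎

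*Proof of Theorem 1.2.* Apply Claim 3.3 as long as more than $Cn/\epsilon^2$ hyperedges remain. The sizes decrease geometrically, so the errors sum to $O(\epsilon/\sqrt C)$. For large $C$, their product lies in $1\pm\epsilon$. ∎

The streaming algorithm uses a version with bounded precision.

**Corollary 3.4.** Let $\Gamma=2^{21}$, $0<\delta<1/3$, and $M\ge C_1n/\delta^2$ for a suitable constant $C_1$. A hypergraph with at most $2M$ hyperedges has a $(1\pm\delta)$ cut-sparsifier with at most $M/8$ hyperedges. Each surviving weight lies in $[\delta w_e/8,\Gamma w_e]$ and has $O(\log(1/\delta))$ significant bits.

*Proof.* At most 21 applications of Claim 3.3 reach the target size, with total error $\delta/4$. Discard the weights below $\delta w_e/4$, and round the others down to relative precision $\delta/4$. ∎

## 4 Sparsifying Insertion-only Streams

The $\log n$ term of Theorem 1.1 is the case $k=0$ of Theorem 1.3. Here we prove the other term.

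**Theorem 4.1.** A $(1\pm\epsilon)$ cut-sparsifier can be computed whp from an insertion-only stream in $O(\epsilon^{-2}n\ell(\log\log m)^3)$ bits.

### 4.1 The Algorithm

Assume $m\ge n/\epsilon^2$, since otherwise we can store the stream. Set
$$L=\lceil\log m\rceil,\qquad h=\lceil3\log\log m\rceil,\qquad\delta=\frac\epsilon{8h},\qquad M=\lceil C_1n/\delta^2\rceil.$$
Let $\kappa$ be the least power of two that is at least $C\epsilon^{-2}hL\log n$, and let $p_j=\min\{1,\kappa/2^j\}$.

We keep buffers $B_0,\dots,B_h$ of weighted hyperedges, whose union is $\tilde H$. We also keep partitions $P_1,\dots,P_L$, initially into singletons, and put $P_0=\{V\}$. To *refresh* means to close $P_j$ under $(\tilde H,2^j)$ for $j=1,\dots,L$, in that order.

**Algorithm 1.** When a hyperedge $e$ arrives:

1. Let its *class* be the largest $j$ such that $e$ lies inside a part of $P_j$. With probability $1-p_j$, discard $e$ and skip the remaining steps.
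2. Put $e$ into $B_0$ with weight $1/p_j$, and refresh.
3. For $a=0,\dots,h-1$: if $B_a$ has at least $M$ hyperedges, reduce it by Corollary 3.4, add the result to $B_{a+1}$, empty $B_a$, and refresh.

At the end of the stream, output $\tilde H$.

By Claim 2.2(a,b), $P_j$ always refines $P_{j-1}$. No buffer other than $B_h$ ever holds more than $2M$ hyperedges.

### 4.2 Analysis of Algorithm 1

We begin with the space.

**Claim 4.2.** Whp, $O(3^hL\kappa n)$ hyperedges enter $B_0$.

*Proof.* Since $p_L\le\kappa/m$, whp at most $2\kappa$ hyperedges of class $L$ are sampled. Fix $j<L$, and put $P=P_{j+1}$ and $\lambda=2^{j+1}$.

After each refresh, $\tilde H$ is $\lambda$-sparse over $P$. Before the next refresh, either some weights grow by a factor of at most $\Gamma$, or one hyperedge is added. If the added hyperedge crosses $P$, its class is at most $j$, so its weight is at most $\lambda$. In both cases $\tilde H$ is $\Gamma\lambda$-sparse over $P$ when the refresh begins. By Claim 2.2(d), the total weight that ever stops crossing $P$ during refreshes is at most $\Gamma\lambda n$. The weight crossing $P$ at the end is at most $\lambda n$.

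Let $S$ be a uniformly random union of parts of $P$. Every weighted hypergraph $G$ satisfies $G(P)/2\le\mathbb E\,\mathrm{cut}_G(S)\le G(P)$. So the output of a reduction has at least $(1-\delta)/2\ge1/3$ times the crossing weight of its input.

Let $A_a$ be the total weight of the hyperedges that cross $P$ at the moment they enter $B_a$, and let $A_{h+1}=0$. Each such hyperedge either stops crossing while in $B_a$, or is still crossing in $B_a$ at the end, or is crossing when $B_a$ is reduced. Therefore
$$A_a\le(\Gamma+1)\lambda n+3A_{a+1},$$
which gives $A_0=O(3^h\lambda n)$. Each sampled hyperedge of class $j$ contributes at least $\lambda/(2\kappa)$ to $A_0$. Summing over $j$ proves the claim. ∎

**Claim 4.3.** Whp, Algorithm 1 uses $O(hM\ell)$ bits.

*Proof.* Each reduction keeps at most an eighth of its input. So the number of hyperedges reaching $B_h$ is $O((3/8)^hL\kappa n)$. Since $(3/8)^h\le(\log m)^{-3}$, this is $O(hn/\epsilon^2)=O(M)$. The buffers thus hold $O(hM)$ hyperedges.

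A weight has $O(\log(1/\delta))$ significant bits and an exponent of magnitude $O(\log m+h\log(1/\delta))$. As $\log(1/\delta)=O(\log m)$, it fits in $O(\ell)$ bits.

The nested partitions fit in $O(n\log n)$ bits. Order the vertices so that all parts are intervals, and record for each consecutive pair the last index $j$ at which they share a part. Reductions and closures are found by exhaustive search within the stated space. ∎

We turn to accuracy. Let $W_a$ consist of everything that ever enters $B_a$, with its weight on entry. Then $W_{a+1}$ is a $(1\pm\delta)$ cut-sparsifier of $W_a-B_a$. Hence, on every cut,
$$\mathrm{cut}_{W_a}\le2\,\mathrm{cut}_{W_0},\qquad|\mathrm{cut}_{\tilde H}-\mathrm{cut}_{W_0}|\le2h\delta\,\mathrm{cut}_{W_0}=\tfrac\epsilon4\,\mathrm{cut}_{W_0}.\tag{2}$$

**Claim 4.4.** Whp, $W_0$ is a $(1\pm3\epsilon/8)$ cut-sparsifier of $H$.

*Proof.* Classes with $p_j=1$ contribute no error. Fix a class $j$ with $p=p_j<1$. Put $\lambda=2^j=\kappa/p$, $\eta=\epsilon/8$, and $\beta=16\ln n/\lambda$. Let $H_j$ consist of the class-$j$ hyperedges seen so far, and let $\hat H_j$ consist of the sampled ones, with weight $1/p$.

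Whenever a family $Q$ is merged in $P_j$, add $\tilde H[Q]$ with its current weights to a hypergraph $Z$. A hyperedge is added at most once, and with its weight in some $W_a$. So (2) gives
$$\mathrm{cut}_Z\le2(h+1)\,\mathrm{cut}_{W_0}.\tag{3}$$

For a sign $\sigma\in\{\pm1\}$, define
$$\phi(S)=\sigma\eta p\big(\mathrm{cut}_{\hat H_j}(S)-\mathrm{cut}_{H_j}(S)\big)-\eta^2p\,\mathrm{cut}_{H_j}(S)-\beta\,\mathrm{cut}_Z(S),$$
$$\Psi=2^{-|P_j|}\sum_{S\subseteq V}\exp\phi(S).$$
Every hyperedge of $H_j$ and $Z$ lies inside a part of $P_j$. So $\phi(S\triangle T)=\phi(S)$ whenever $T$ is a union of parts, and consequently $\exp\phi(S)\le\Psi$ for all $S$. Initially $\Psi=1$.

*Arrivals.* Let $X$ indicate whether a new class-$j$ hyperedge is sampled. The terms of $\Psi$ whose sets cut it are multiplied by $\exp(\sigma\eta(X-p)-\eta^2p)$. The conditional expectation of this factor is at most $\exp\big(p(\mathrm e^{\sigma\eta}-1-\sigma\eta-\eta^2)\big)\le1$.

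*Merges.* Suppose a family $Q$ with $t$ members is merged. It is $\lambda$-strong in $G=\tilde H[Q]$. Let $\mathcal T$ be the group, under symmetric difference, of the $2^t$ unions of members of $Q$. Before the merge, $\phi$ is constant on each coset of $\mathcal T$.

In a given coset, choose $S_0$ minimizing $\mathrm{cut}_G$. Since $c_e(T)\le c_e(S_0)+c_e(S_0\triangle T)$, every $T\in\mathcal T$ has $\mathrm{cut}_G(S_0\triangle T)\ge\mathrm{cut}_G(T)/2$. Group the nontrivial $T$ by $a=\lceil\mathrm{cut}_G(T)/\lambda\rceil$, noting that $\mathrm{cut}_G(T)\ge a\lambda/2$. Claim 2.2(e) gives
$$\sum_{T\in\mathcal T}\exp\big(-\beta\,\mathrm{cut}_G(S_0\triangle T)\big)\le2\Big(1+\sum_{a\ge1}n^{2a}n^{-4a}\Big)\le2\Big(1+\frac1n\Big).$$
So the sum over the coset is multiplied by at most $2^{1-t}(1+1/n)$, while $2^{-|P_j|}$ is multiplied by $2^{t-1}$. Thus $\Psi$ grows by a factor of at most $1+1/n$.

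*Conclusion.* There are fewer than $n$ merges, so $\mathbb E\Psi\le3$ at the end. By Markov's inequality, whp $\phi(S)\le O(\log n)$ for all $S$ and both signs.

If $S$ splits no part of $P_j$, it cuts no hyperedge of $H_j$. Otherwise, the first merge that created a part split by $S$ shows that $\mathrm{cut}_Z(S)\ge\lambda$, and so $\log n=O(\beta\,\mathrm{cut}_Z(S))$. In both cases, dividing by $\eta p$ and using (3),
$$|\mathrm{cut}_{\hat H_j}(S)-\mathrm{cut}_{H_j}(S)|\le\eta\,\mathrm{cut}_{H_j}(S)+O\Big(\frac{h\log n}{\eta\kappa}\Big)\mathrm{cut}_{W_0}(S).$$
Sum over $j$. For large $C$ we obtain $|\mathrm{cut}_{W_0}-\mathrm{cut}_H|\le\eta\,\mathrm{cut}_H+\eta\,\mathrm{cut}_{W_0}$, which implies the claim. ∎

*Proof of Theorem 4.1.* Claim 4.3 gives $O(h^3n\ell/\epsilon^2)$ bits. By Claim 4.4 and (2), every cut is preserved within a factor $(1\pm3\epsilon/8)(1\pm\epsilon/4)\subseteq1\pm\epsilon$. ∎

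## 5 Sparsifying Bounded-deletion Streams

In this section we reset $\kappa=\lceil C\epsilon^{-2}\log n\rceil$ and prove the following form of Theorem 1.3.

**Theorem 5.1.** A $(1\pm\epsilon)$ cut-sparsifier can be computed whp from a stream with at most $k$ deletions in $O(\kappa n\ell\log(2+\min\{k,m\}/\kappa))$ bits.

Assume $m\ge\kappa n$, since otherwise we can store the hypergraph. Let $L$ be the least integer with $\kappa2^L\ge m$, and let $H$ be the final hypergraph.

### 5.1 Choosing Strong Components at Random

We first describe the procedure without regard to space. For $0\le i\le L$, let $G_i$ and $G_i'$ be samples of $H$ at rate $2^{-i}$, all independent.

**Algorithm 2.**

1. Let $P_{L+1}$ be the partition into singletons, and let $P_0=\{V\}$.
2. For $i=L,\dots,1$, draw $P_i$ from the coarsenings $R$ of $P_{i+1}$, with probability proportional to $2^{\kappa|R|-G_i(R)}$.
3. With $E_i=H[P_{i+1}]\setminus H[P_i]$, output $\bigcup_{i=0}^L2^i\cdot(G_i'\cap E_i)$.

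The procedure reads only the sets $G_i[P_{i+1}]$ and $G_i'[P_{i+1}]$.

**Claim 5.2.** Whp the following hold for all $1\le i\le L$.

1. $H$ is $8\kappa2^i$-sparse over $P_i$.
2. For each $W\in P_i$, the family $P_{i+1}|_W$ is $(\kappa2^i/8)$-strong in $H$.

*Proof.* Condition on $P=P_{i+1}$, and write $G=G_i$, $R=P_i$, and $p=2^{-i}$. We first fix $G$ and prove the analogous statements for $G$. Let $\mu$ be the law of $R$.

Suppose that $P|_W$ is not $(\kappa/2)$-strong in $G$ for some $W\in R$. Split $W$ along a witness with $t\ge2$ members. The resulting partition $R'$ has $\mu(R')\ge2^{\kappa(t-1)/2}\mu(R)$. Given $R'$ and $t$, there are at most $n^t$ possibilities for $R$. So this event has probability at most $\sum_{t\ge2}n^t2^{-\kappa(t-1)/2}$.

Suppose instead that all these families are $(\kappa/2)$-strong, but $G$ is not $2\kappa$-sparse over $R$. By Claim 2.2(a), some $Q\subseteq R$ with $|Q|\ge2$ is $2\kappa$-strong. Merge it into one part $W$ to obtain $R'$. With $a=\lceil2G(Q)/\kappa\rceil$,
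$$\mu(R')/\mu(R)=2^{G(Q)-\kappa(|Q|-1)}\ge2^{G(Q)/2}\ge2^{a\kappa/8}.$$
By Claim 2.2(c), $P|_W$ is $(\kappa/2)$-strong. Given $R'$ and $a$, there are therefore at most $n$ choices of $W$ and, by Claim 2.2(e), at most $n^{2a}$ choices of $Q$. This event has probability at most $\sum_{a\ge1}n^{2a+1}2^{-a\kappa/8}$.

So whp $G$ is $2\kappa$-sparse over $R$, and each $P|_W$ is $(\kappa/2)$-strong in $G$.

Now condition on $R$ instead. Adding one hyperedge to $G$ multiplies both the weight of $R$ and the normalizing sum by factors in $[1/2,1]$. It therefore multiplies $\Pr[R\mid G]$ by a factor in $[1/2,2]$. By Bayes' rule, given $R$ and the status of all other hyperedges, each $e\in H$ belongs to $G$ with probability in $[p/2,2p]$. Revealing the hyperedges one at a time shows that, given $R$, the sample $G$ stochastically dominates an independent sample at rate $p/2$ and is dominated by one at rate $2p$.

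By Claim 2.3(iii), whp every $Q\subseteq R$ with $H(Q)\ge(8\kappa/p)(|Q|-1)$ has $G(Q)\ge2\kappa(|Q|-1)$. Together with the sparsity of $G$, this proves statement 1.

For each $W\in R$ violating statement 2, fix a witness $Q$, so that $2pH(Q)<\frac\kappa4(|Q|-1)$. By a Chernoff bound, whp $G(Q)<\frac\kappa2(|Q|-1)$. This contradicts the strength of $P|_W$ in $G$. ∎

Statement 1 also holds for $i=L+1$, because $m\le\kappa2^L$. The samples $G_i,G_i'$ are independent of $P_{i+1}$, so Claim 2.3(ii) shows that whp
$$G_i\text{ and }G_i'\text{ are }32\kappa\text{-sparse over }P_{i+1}\text{ for all }0\le i\le L.\tag{4}$$

**Claim 5.3.** Whp, Algorithm 2 outputs a $(1\pm\epsilon)$ cut-sparsifier with at most $32\kappa n$ hyperedges.

*Proof.* The size follows from (4) and Claim 2.2(d), summed over $i$.

For accuracy, condition on partitions satisfying Claim 5.2. Let $U$ be $H$ with weight $2^{-i}$ on $E_i$. Then $X=\bigcup_i(G_i'\cap E_i)$ is an independent sample with probabilities given by $U$. By Claim 2.2(c) and downward induction on $i$, every part of $P_i$ with $i\ge1$ is $(\kappa/8)$-strong in $U$.

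Let $U_i$ and $X_i$ be the restrictions of $U$ and $X$ to the hyperedges inside parts of $P_i$. Apply Claim 2.3(i) to each part. Whp, for all $i\ge1$, the cuts of $X_i$ are within $1\pm\epsilon$ of those of $U_i$. Finally,
$$H=E_0+2U_1+\sum_{i=2}^L2^{i-1}U_i,$$
and the output is the same sum with $X_i$ in place of $U_i$. ∎

### 5.2 Streaming Implementation

Call level $i$ *low* if $\kappa2^i<k$, and *high* otherwise. Low levels use the following sketch.

**Claim 5.4.** There is an $\mathbb F_2$-linear sketch of $O(\kappa n\ell)$ bits, seed included, with the following property. For any fixed $G$ and $P$ such that $G$ is $32\kappa$-sparse over $P$, the set $G[P]$ can whp be recovered from $P$ and the sketch of $G$, in $O(\kappa n\ell)$ space.

*Proof.* Let $b=\lceil128\kappa\log(N+1)\rceil$. For each possible hyperedge $e$, choose vectors $z_{e,v}\in\mathbb F_2^b$, $v\in e$, uniformly subject to $\sum_{v\in e}z_{e,v}=0$. For each vertex $v$, store $y_v=\sum_{e\in G:\,v\in e}z_{e,v}$.

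The sums $y_W=\sum_{v\in W}y_v$, for $W\in P$, depend only on $G[P]$. The decoder searches for a set $F$ of crossing hyperedges that is $32\kappa$-sparse over $P$ and has the same sums. Every candidate has at most $32\kappa n$ hyperedges.

If $F\ne G[P]$, then $D=F\triangle G[P]$ is nonempty and has all sums zero. View $D$ as a hypergraph on the parts of $P$, and let $t\ge1$ be $|P|$ minus its number of connected components. Sparsity, applied to each component, gives $|D|\le64\kappa t$. So for each $t$ there are at most $(N+1)^{64\kappa t}\le2^{bt/2}$ possible sets $D$.

For fixed $D$, the vector of sums is uniform among the vectors that add to zero on each component. It therefore vanishes with probability $2^{-bt}$.

Vanishing is a linear condition on the at most $Nrb$ free bits defining $z$. Generate those bits by Theorem 2.6 with $\xi=2^{-bn}$. The seed has $O(bn)$ bits, and each vanishing probability at most doubles. The decoder fails with probability at most $\sum_{t\ge1}2\cdot2^{-bt/2}$. ∎

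Let $H^+$ be the multi-hypergraph of all insertions so far, ignoring deletions.

**Algorithm 3.**

- *Low level $i$.* Decide membership in $G_i$ and $G_i'$ with separate $200\kappa n$-wise independent hash functions. Maintain the sketch of Claim 5.4 for each sample.
- *High level $i$.* Maintain a partition $R_i$, initially into singletons. Using fresh coins, put each inserted hyperedge into each of $A_i,G_i,G_i'$ independently with probability $2^{-i}$. Then close $R_i$ under $(A_i,34\kappa)$. A deletion removes the hyperedge from $G_i$ and $G_i'$, but not from $A_i$. Store only $A_i[R_i]$, $G_i[R_i]$, and $G_i'[R_i]$.
- *At the end.* Run Algorithm 2, reading $G_i[P_{i+1}]$ and $G_i'[P_{i+1}]$ from the sketches or the stored lists.

### 5.3 Analysis of Algorithm 3

**Claim 5.5.** Whp, Algorithm 3 stays within the space bound of Theorem 5.1.

*Proof.* There are $O(\log(2+\min\{k,m\}/\kappa))$ low levels. Each hash function is a polynomial of degree $O(\kappa n)$ over a field of size $2^{O(\ell)}$. So each low level costs $O(\kappa n\ell)$ bits. All partitions together cost $O(Ln\log n)=O(\kappa n\ell)$ bits.

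For the high levels, put $S_i=\Pi_{68\kappa2^i}(H^+)$ and $S_{-1}=\{V\}$. Each $S_i$ only coarsens over time, so fewer than $2n$ sets are ever parts of it. Apply Claim 2.3(i) with $\eta=1/2$ to each such set at the time it first appears. Whp the set is $34\kappa$-strong in $A_i$ from then on. By Claim 2.2(b), $S_i$ then refines $R_i$ after every update. So all hyperedges stored at level $i$ cross $S_i$.

Fix a time and let $d_i=H^+(S_i)$. Claim 2.2(d) gives $d_i-d_{i-1}\le68\kappa2^i(|S_i|-|S_{i-1}|)$. Hence
$$\sum_{i=0}^L2^{-i}d_i\le2\sum_{i=0}^L2^{-i}(d_i-d_{i-1})\le136\kappa n.$$
By a Chernoff bound, $O(\kappa n)$ hyperedges are stored, except with probability $\exp(-\kappa n)$. If a high level exists, then $k\le\kappa2^L\le2m$, so the stream has at most $m+2k\le5\cdot2^n$ updates. A union bound covers all times.

Finally, by (4), the weights in Step 2 of Algorithm 2 are powers of two with exponents of magnitude $O(\kappa n)$. So $P_i$ can be drawn within the same space by enumerating coarsenings. ∎

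**Claim 5.6.** Claims 5.2 and 5.3, and statement (4), remain true when the low levels are sampled by the hash functions of Algorithm 3.

*Proof.* We use a standard inclusion–exclusion estimate. Fix $P_{i+1}$ satisfying statement 1 of Claim 5.2. Put $s=H(P_{i+1})$, $p=2^{-i}$, and $t=200\kappa n$, so that $sp\le16\kappa n$. Let $X$ be $G_i[P_{i+1}]$ or $G_i'[P_{i+1}]$. If $s\le t$, then $X$ is already a fully independent sample.

Otherwise, take a set $A$ of $a<t$ crossing hyperedges. The Bonferroni inequalities place $\Pr[X=A]$ in an interval of length $\binom{s-a}{t-a}p^t$, and this interval is the same for all $t$-wise independent distributions. The lengths sum over $A$ to at most $2^t\binom stp^t$. Also, $\Pr[|X|\ge t]\le\binom stp^t$.

So $X$ is within total variation distance $(2\mathrm e\,sp/t)^t\le2^{-t}$ of a fully independent sample. Coupling the two executions for $i=L,\dots,0$ proves the claim. ∎

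**Claim 5.7.** Whp, Algorithm 3 reads all the sets $G_i[P_{i+1}]$ and $G_i'[P_{i+1}]$ correctly.

*Proof.* Consider the execution of Algorithm 2 on the true samples. It is independent of the sketch seeds, so (4) and Claim 5.4 handle the low levels.

Let $i$ be high, and put $\Pi=\Pi_{17\kappa2^i}(H^+)$ at the end of the stream. By Claim 2.3(ii), whp $A_i$ is $34\kappa$-sparse over $\Pi$. The parts of $R_i$ are $34\kappa$-strong in $A_i$ by Claim 2.2(a,c). So $R_i$ refines $\Pi$ by Claim 2.2(b).

Deleting $k\le\kappa2^i$ hyperedges leaves every part of $\Pi$ at least $16\kappa2^i$-strong in $H$. Since $H$ is $16\kappa2^i$-sparse over $P_{i+1}$, Claim 2.2(b) shows that $\Pi$ refines $P_{i+1}$. A hyperedge crossing $P_{i+1}$ therefore crossed $R_i$ at all times, and was never dropped because of a contraction. ∎

*Proof of Theorem 5.1.* Claim 5.5 bounds the space. By Claim 5.7, Algorithm 3 carries out Algorithm 2, whose output is a sparsifier by Claims 5.3 and 5.6. ∎

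## 6 Lower Bounds for Streaming Sparsification

We prove Theorem 1.4 using one construction with parameters $d,s,J$.

Set aside $\lfloor n/2\rfloor$ vertices as a *core*. A *tag* is a nonempty subset of the core of size at most $r-2$. Let $\mathcal U$ be the set of tags and $q=\lfloor\sqrt{|\mathcal U|}\rfloor$. Since $r\ge3$, we have $\log q=\Omega(\ell)$. We will choose $d\le n/4$ and $s2^J\le q$.

Outside the core, place $\lfloor n/(4d)\rfloor$ disjoint copies of $K_{d,d}$, called *gadgets*. Their edges are called *slots*. For each slot $f$, *scale* $0\le j<J$, and index $a\in[s]$, draw an independent uniform *symbol* $x_{f,j,a}\in[q]$. For each slot, also draw an independent uniform injection
$$\pi_f:\{(j,a,b):0\le j<J,\ a\in[s],\ b\in[2^j]\}\times[q]\to\mathcal U.$$
The *copies* of the symbol $x_{f,j,a}$ are the $2^j$ hyperedges $f\cup\pi_f(j,a,b,x_{f,j,a})$. Given $\pi$, any one copy reveals the symbol.

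Insert all copies in lexicographic order, and let $\Sigma$ be the resulting memory state. Deletions below are also made in lexicographic order.

For every $x$, the labels $(j,a,b)$ of a slot receive their tags by a uniform injection. Condition on the set of inserted hyperedges, on the algorithm's coins, and on which hyperedges are copies of each deleted symbol. This determines the algorithm's output, while the remaining labels are matched uniformly to the remaining hyperedges of their slot. Thus:

> (★) A surviving hyperedge chosen from this information is a uniformly random surviving copy in its slot.

A *decoder* for a gadget and a scale $j$ receives $\Sigma$, $\pi$, and the gadget's symbols of scales above $j$. It tries to guess the gadget's symbols of scale $j$.

**Claim 6.1.** Suppose that for every gadget and scale, some decoder guesses an $\Omega(1)$ fraction of the symbols correctly in expectation. Then the algorithm uses $\Omega(ndsJ\ell)$ bits.

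*Proof.* Let $x_{f,>j}$ denote the symbols of scale above $j$ in the gadget containing $f$. Independence of the symbols and the chain rule give
$$I(\Sigma;x\mid\pi)\ge\sum_{f,j,a}I(\Sigma;x_{f,j,a}\mid\pi,x_{f,>j}).$$
By Fano's inequality, a symbol guessed with probability $p$ contributes at least $p\log q-1$. There are $\Omega(ndsJ)$ symbols. ∎

**Claim 6.2.** Success probability $2/3$ requires $\Omega(\epsilon^{-2}n\ell\log(2+\epsilon^4k))$ bits.

*Proof.* Take
$$s=1,\qquad d=\max\{1,\lfloor\epsilon^{-2}/1152\rfloor\},\qquad J=\lfloor\log\min\{2+k/d^2,\ q\}\rfloor.$$
Since $k\le N$, we have $J=\Omega(\log(2+\epsilon^4k))$.

The decoder deletes all copies of scale above $j$ in its gadget. This takes at most $d^2(2^J-2)\le k$ deletions, and leaves $u=2^{j+1}-1$ hyperedges in each of the gadget's slots. Suppose the output is a correct sparsifier, and let $uw_f$ be its total weight in slot $f$.

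We show that at least half of these slots have $w_f>0$. For $d=1$ this follows from $\epsilon<1$. Otherwise, let $A$ and $B$ be subsets of the two sides of the gadget. Tags are nonempty, so $\mathrm{cut}(A)+\mathrm{cut}(B)-\mathrm{cut}(A\cup B)$ is the weight in the slots of $A\times B$. Hence $|\sum_{f\in A\times B}(w_f-1)|\le3\epsilon d^2$. Splitting by signs, all $\alpha,\beta\in\{\pm1\}^d$ satisfy
$$\sum_{v,v'}\alpha_v\beta_{v'}(w_{vv'}-1)\le12\epsilon d^2.$$

Let $z_v$ count the slots at $v$ with $w_f=0$, and let $z=\sum_vz_v$, where $v$ ranges over the first side. Choose $\beta$ at random and then $\alpha$ optimally. By Khintchine's inequality, the left side has expectation at least $\sum_v\sqrt{z_v/2}\ge z/\sqrt{2d}$. Therefore $z\le12\epsilon\sqrt{2d}\,d^2\le d^2/2$.

The decoder takes the lexicographically first output hyperedge in each slot. By (★), it has scale $j$ with probability $2^j/u\ge1/2$. The expected fraction of symbols recovered is at least $\frac23\cdot\frac12\cdot\frac12$, and Claim 6.1 applies. ∎

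**Claim 6.3.** Success probability $1-1/n$ requires $\Omega(n\ell\log n\log(1+k/\log n))$ bits.

*Proof.* Assume $k\ge1$, and take
$$d=1,\qquad s=\min\{k,\lfloor(\log n)/206\rfloor\},\qquad J=\lfloor\log\min\{1+k/s,\ q/s\}\rfloor.$$
Then $sJ=\Omega(\log n\log(1+k/\log n))$. A gadget is a single slot with $s(2^J-1)\le k$ hyperedges, so any subset of them may be deleted.

The decoder keeps a set $T$ of positions of recovered symbols, initially empty, and runs $\lceil s/2\rceil$ rounds. In each round it restarts the algorithm from $\Sigma$ and deletes all copies of the symbols that are in $T$ or have scale above $j$. It takes the first output hyperedge in the slot and adds that hyperedge's symbol to $T$. For the analysis, fix independent coins for the continuation associated with each possible $T$.

Consider an idealized decoder that takes the first surviving hyperedge of the slot whenever the output is incorrect. Property (★) applies to it in every round. Say that a symbol of scale $j-i$ has *depth* $i$. In each round at least $s2^{j-1}$ copies of depth $0$ survive, and at most $s2^{j-i}$ copies have depth $i$. So the recovered symbol has depth $0$ with probability at least $1/3$, and its expected depth is at most $\sum_ii\,2^{1-i}=4$. By Markov's inequality, the total depth of $T$ stays at most $100s$ with probability at least $0.96$.

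The number of sets $T$ of total depth at most $100s$ is at most
$$2^{100s}\prod_{i\ge0}(1+2^{-i})^s\le2^{103s}\le\sqrt n.$$
Given $x$ and $\pi$, each such set defines a fixed stream. So the algorithm is correct on all of them with probability at least $1-n^{-1/2}$.

The real and idealized decoders therefore agree with probability at least $0.95$. The real decoder recovers at least $(1/3-0.05)\lceil s/2\rceil\ge s/8$ symbols of scale $j$ in expectation, and Claim 6.1 applies. ∎

*Proof of Theorem 1.4.* Combine Claims 6.2 and 6.3. ∎
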